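\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exa}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Donsker--Varadhan asymptotics on amenable groups with applications to
random walks on wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Donsker--Varadhan theorem for concave functionals of the occupation
times of any symmetric random walk on any infinite amenable group. No scaling
limit or moment condition is assumed, and neither amenability nor symmetry can
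be dropped. For the number of visited sites we obtain an error term of optimal
order. The results give log-asymptotics for return probabilities on wreath
products.
\end{abstract}

\section{Introduction}

We study two linked quantities: the Laplace transform of the number $D_n$ of
sites visited by a random walk up to time $n$, and the probability of return on
a lamplighter group. Donsker and Varadhan \cite{DV} found the log-asymptotics of
the first for symmetric walks on $\Z^d$ attracted to a stable law. Saloff-Coste
and Zheng \cite{SZ} extended their theorem to operator-stable limits. Both
proofs rescale the walk and project it onto a torus. We show that the theorem
needs neither a scaling limit nor the lattice.

Throughout, $G$ is an infinite countable group and $\mu$ is a symmetric
probability measure whose support generates $G$. Let $(X_n)$ be the random walk
driven by $\mu$ and started at $e$, and let $Pf(x)=\sum_yf(xy)\mu(y)$. For a
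finite set $A$, let $P_A$ be the restriction of the matrix $P$ to $A$, and let
$1-\lambda(A)$ be its spectral radius. The spectral profile of $\mu$ is
\[
\Lambda(v)=\inf\{\lambda(A):1\le|A|\le v\}.
\]
For $\beta>0$, set
\begin{equation}\label{chin}
\chi_n=\min_{v\ge1}\{n\Lambda(v)+\beta v\}.
\end{equation}
We write $a_n\sim b_n$ if $a_n/b_n\to1$, and $a_n\asymp b_n$ if the ratio stays
between two positive constants.

\begin{theo}\label{th-range}
If $G$ is amenable, then $\log\E(e^{-\beta D_n})\sim-\chi_n$. If in addition $G$
is finitely generated and not virtually cyclic, then
\[
\log\E(e^{-\beta D_n})=-\chi_n+O\big(\chi_n^{3/2}n^{-1/2}\big).
\]
\end{theo}

The next statement shows that this error term cannot be improved.

\begin{theo}\label{th-srw}
For simple random walk on $\Z^d$, $d\ge2$,
\[
\log\E(e^{-\beta D_n})+\chi_n\asymp n^{\frac{d-1}{d+2}}
\quad\text{and}\quad
\log\E(e^{-\beta D_n})=-c_{d,\beta}\,n^{\frac d{d+2}}
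+O\big(n^{\frac{d-1}{d+2}}\big).
\]
Here $c_{d,\beta}=\frac{d+2}2\beta^{2/(d+2)}(2\lambda_1/d)^{d/(d+2)}$, and
$\lambda_1$ is the lowest Dirichlet eigenvalue of $-\frac1{2d}\Delta$ in the ball
of volume one.
\end{theo}

A correction of this order was predicted by Lubensky \cite{Lu}. Weaker error
terms come from the methods of \cite{Bo,Sz}. Ding, Fukushima, Sun and Xu
\cite{DFSX} proved that, under the path measure weighted by $e^{-\beta D_n}$, the
boundary of the range has at most $n^{(d-1)/(d+2)}(\log n)^a$ points with high
probability. We know of no earlier proof of the error term in Theorem
\ref{th-srw}.

Our main result concerns more general functionals. Let
$l(n,x)=\#\{0\le k\le n:X_k=x\}$ and $\En(f)=\langle(I-P)f,f\rangle$. Given
$F:[0,\infty)\to[0,\infty)$, define
\begin{equation}\label{chiF}
J(f)=\En(f)+\sum_xF(f(x)^2),\qquad \chi_F(t)=\inf\{J(f):\|f\|_2^2=t\},
\end{equation}
where $f$ runs over finitely supported non-negative functions.

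\begin{theo}\label{th-F}
Assume that $G$ is amenable and that $F$ is concave, with $F(0)=0$ and
$F\not\equiv0$. Then
\[
\log\E\Big(e^{-\sum_xF(l(n,x))}\Big)\sim-\chi_F(n).
\]
\end{theo}

Such functionals were treated by Biskup and K\"onig \cite{BK} for simple random
walk on $\Z^d$. The main theorem of \cite{SZ} (Theorem 3.9 there) assumes that
$G=\Z^d$, that $\mu$ is attracted to an operator-stable law, and that $F$
satisfies a matching scaling condition. Theorem \ref{th-F} removes all three
assumptions. The two remaining hypotheses on the walk, amenability and symmetry,
cannot be dropped (Proposition \ref{pro-needed}).

Now let $K$ be a second group. An element of the wreath product $K\wr G$ consists
of a position in $G$ and a finitely supported configuration of $K$-valued lamps.
Given a measure $\nu$ on $K$, one step of the switch-walk-switch walk
$q=\nu*\mu*\nu$ changes the current lamp by $\nu$, moves by $\mu$, and changes
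the new lamp by $\nu$. Here is the simplest case of Theorem \ref{th-wreath}.

\begin{theo}\label{th-lamp}
If $G$ is amenable, $K$ is finite and non-trivial, and $\nu$ is uniform, then
\[
\log q^{(2n)}(e)\sim-\min_{v\ge1}\{2n\Lambda(v)+v\log|K|\}.
\]
\end{theo}

Exact log-asymptotics over $\Z^d$ are in \cite{PS,SZ}. Over general amenable
bases, the results known to us determine $\log q^{(2n)}(e)$ only up to
multiplicative constants; see \cite{Er,SZ2}, and \cite{Gi} for graphs. For the
regular tree, which is not amenable, An and Pan \cite{AP} recently found the
correction to the exponential decay.

The upper bounds rest on two martingales. The first (Lemma \ref{lem-mart}) is, in
its simplest case, the density of the time-changed vertex-reinforced jump process
of Sabot and Tarr\`es \cite{ST}. Like the local time bounds of \cite{BHK}, it
loses a factor at each visited site. We make this loss negligible by observing
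the walk only on sparse sets. The second martingale gives the error term. It
guesses the range of the walk as the walk proceeds, and the wrong guesses are
counted by Novikoff's argument for the perceptron \cite{No}.

\section{Dirichlet forms and spectral profiles}

We write $\|f\|$ for the $\ell^2$ norm and
\[
\En(f,g)=\tfrac12\sum_{x,y}(f(xy)-f(x))(g(xy)-g(x))\mu(y).
\]
If $\theta$ is $L$-Lipschitz and $\theta(0)=0$, then
$\En(\theta\circ f)\le L^2\En(f)$. Each $z\in G$ is a product of elements of the
support of $\mu$, so there is a constant $C_z$ such that
\begin{equation}\label{transl}
\|f(\cdot\,z)-f\|^2\le C_z\En(f),\qquad f\in\ell^2(G).
\end{equation}
It follows that $\Lambda(v)>0$ for every $v$. Indeed, fix a finite set with more
than $v^2$ elements. If $f$ is supported in $A$ and $|A|\le v$, this set contains
some $z\notin A^{-1}A$, and the left side of \eqref{transl} is then $2\|f\|^2$.
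By Kesten's theorem \cite{Ke}, $\Lambda(v)\to0$ if and only if $G$ is amenable.

\subsection{The variational problem}

\begin{defin}
A function $F:[0,\infty)\to[0,\infty)$ is \emph{admissible} if it is concave,
$F(0)=0$, $F\not\equiv0$, and $F(s)=o(s)$ at infinity.
\end{defin}

An admissible $F$ is non-decreasing, subadditive and positive on $(0,\infty)$, and
$F(s)/s$ is non-increasing. The function $F=\beta\one_{(0,\infty)}$ is admissible,
and for it $\chi_F(n)=\chi_n$.

\begin{lem}\label{lem-basic}
Let $F$ be admissible, $0\le f\in\ell^2(G)$ and $b,t>0$. Then
\begin{gather}
J(f)\ge\min\{1,\|f\|^2/t\}\,\chi_F(t),\label{scale}\\
\|f-(f-b)_+\|^2\le\frac{b^2}{F(b^2)}\sum_xF(f(x)^2).\label{trunc}
\end{gather}
Moreover $\chi_F(t)\to\infty$, and $\chi_F(t)=o(t)$ if $G$ is amenable.
\end{lem}

\begin{proof}
We have $J(af)\le\max\{1,a^2\}J(f)$, which gives \eqref{scale} for finitely
supported $f$. In general, apply this to $(f-b)_+$ and let $b\downarrow0$.
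Inequality \eqref{trunc} follows from $F(s)\ge F(b^2)\min\{1,s/b^2\}$.

Suppose that $J(f)\le C$, and put $v=1+C/F(1)$. Then $(f-1)_+$ is supported on at
most $v$ points, so its squared norm is at most $C/\Lambda(v)$. By \eqref{trunc},
$\|f\|$ is bounded in terms of $C$. Hence $\chi_F(t)\to\infty$.

For a fixed finitely supported $f$ of norm one, $J(\sqrt tf)/t\to\En(f)$. If $G$
is amenable, $\En(f)$ can be made arbitrarily small.
\end{proof}

\subsection{Nets}

Call $S\subset G$ a \emph{net} if there is a constant $C_S$ such that
$\|w\|^2\le C_S\En(w)$ for all $w\in\ell^2(G)$ vanishing on $S$. The group $G$
itself is a net.

\begin{lem}\label{lem-net}
For every $m$, the group $G$ contains $m$ pairwise disjoint nets.
\end{lem}

\begin{proof}
Take $B\subset G$ with $|B|=m$. Let $S$ be maximal among the sets for which the
translates $sB$, $s\in S$, are disjoint. The $m$ sets $Sb$, $b\in B$, are
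disjoint. By maximality $G=SBB^{-1}$, so $G=SbD$ with $D=B^{-1}BB^{-1}$. If $w=0$
on $Sb$, then $\|w\|^2\le\sum_{z\in D}\|w(\cdot\,z)-w\|^2$. Now apply
\eqref{transl}.
\end{proof}

Let $S$ be a net and $g\in\ell^2(G)$. Among the functions in $\ell^2(G)$ that
agree with $g$ on $S$, exactly one minimizes $\En$. We call it $H_Sg$. The map
$H_S$ is linear and bounded. It preserves positivity, because
$\En(|f|)\le\En(f)$. We have $(I-P)H_Sg=0$ off $S$, and therefore
\begin{equation}\label{harm}
\|g-H_Sg\|^2\le C_S\En(g-H_Sg)\le C_S\En(g).
\end{equation}

\section{Concave functionals of the occupation times}

Set
\[
Z_n(F)=\E\Big(e^{-\sum_xF(l(n,x))}\Big),\qquad
Z^e_n(F)=\E\Big(e^{-\sum_xF(l(n,x))}\one_{\{X_n=e\}}\Big).
\]
The two theorems of this section are proved in Section \ref{sec-proofs}.

\begin{theo}\label{th-main}
If $G$ is amenable and $F$ is admissible, then
\[
\log Z_n(F)\sim-\chi_F(n)\quad\text{and}\quad\log Z^e_{2n}(F)\sim-\chi_F(2n).
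\]
\end{theo}

\begin{rem}
Any $F$ as in Theorem \ref{th-F} has the form $F(s)=as+F_0(s)$, with $a\ge0$ and
$F_0$ admissible or zero. Then $Z_n(F)=e^{-a(n+1)}Z_n(F_0)$ and
$\chi_F(n)=an+\chi_{F_0}(n)$. So Theorem \ref{th-F} follows, with the second-order
term when $a>0$. Under the hypotheses of \cite[Theorem 3.9]{SZ}, $\chi_F(n)$ is
thus equivalent to the quantity $k(\eta,\widetilde F)\,n/a_n$ found there.
\end{rem}

For the error term we use the resolvent
\begin{equation}\label{res}
R(s)=\langle(1+s-P)^{-1}\delta_e,\delta_e\rangle
=\sup_{f\ne0}\frac{f(e)^2}{\En(f)+s\|f\|^2},\qquad s>0.
\end{equation}

\begin{theo}\label{th-error}
Assume that $G$ is amenable and that, for some $a\in(0,1/2)$,
\begin{equation}\label{R}
R(s)\le Cs^{-a},\qquad0<s\le1.
\end{equation}
Let $F=\beta\one_{(0,\infty)}$. Then
$\log Z_n(F)=-\chi_n+O(\chi_n^{3/2}n^{-1/2})$. The same holds for $Z^e_n(F)$ along
even $n$.
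\end{theo}

\begin{rem}
Condition \eqref{R} holds for every transient walk. It also holds for every $\mu$
if $G$ is finitely generated and not virtually cyclic. Such a group has at least
quadratic growth, so a lazy simple random walk on it has return probability
$O(1/n)$; see \cite[Chapter VI]{VSC}. By \eqref{transl}, the Dirichlet form of
that walk is at most a constant times $\En$. Then \eqref{res} gives
$R(s)\le C\log(2/s)$. Thus Theorems \ref{th-main} and \ref{th-error} imply Theorem
\ref{th-range}.
\end{rem}

When $F$ varies slowly, the answer depends on $\mu$ only through $\Lambda$.

\begin{pro}\label{pro-slow}
If $G$ is amenable and $F$ is admissible and slowly varying at infinity, then
$\chi_F(t)\sim\inf_{v\ge1}\{t\Lambda(v)+vF(t/v)\}$.
\end{pro}

\begin{proof}
Jensen's inequality shows that $\chi_F(t)$ is at most the infimum. Conversely, fix
$\epsilon\in(0,1)$ and take $f$ with $\|f\|^2=t$ and $J(f)\le\chi_F(t)+1$. Put
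$\Phi=\sum F(f^2)$. Let $s$ be the least number with
$\sum_{f^2\le s}f^2\ge\epsilon t$. Then $\Phi\ge\epsilon tF(s)/s$. Since
$\Phi=o(t)$, we get $s\to\infty$.

The function $g=(f-\epsilon\sqrt s)_+$ satisfies $\|g\|^2\ge(1-\epsilon)^3t$. With
$v=\max\{|\mathrm{supp}\,g|,\epsilon t/s\}$ we obtain
$\En(f)\ge(1-\epsilon)^3t\Lambda(v)$. Also
$\Phi\ge vF(\epsilon^2s)\ge(1-o(1))vF(t/v)$, because $t/v\le s/\epsilon$.
\end{proof}

\begin{exa}
On $\Z$, let $\mu(k)\sim c|k|^{-1}(\log|k|)^{-1-\alpha}$ with $\alpha>0$. This
measure is in no domain of attraction. Testing with the indicator of an interval,
and bounding the row sums of $P_A$, gives
\[
\mu(\{|k|>v\})-v\max_{|k|>v}\mu(k)\le\Lambda(v)\le\sum_k\mu(k)\min\{1,|k|/v\}.
\]
Hence $\Lambda(v)\sim(2c/\alpha)(\log v)^{-\alpha}$ and
$\log\E(e^{-\beta D_n})\sim-(2c/\alpha)\,n(\log n)^{-\alpha}$.
\end{exa}

The definitions of $\lambda(A)$ and $\chi_n$ make sense for non-symmetric $\mu$ as
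well. A drift already breaks Theorem \ref{th-range}, so the natural question is
whether it holds for irreducible walks whose return probability decays
subexponentially. It does not.

\begin{pro}\label{pro-needed}
\begin{enumerate}
\item If $G$ is not amenable, then $\log\E(e^{-\beta D_n})\sim-\chi_n$ fails for
all small $\beta>0$.
\item There is a non-symmetric probability measure $\mu$ on $\Z$, with
$\mu(\pm1)>0$ and $\limsup\mu^{(n)}(0)^{1/n}=1$, such that for $\beta=1$
\[
\liminf_{n\to\infty}\frac{-\log\E(e^{-D_n}\one_{\{X_n=0\}})}{\chi_n}=0.
\]
\end{enumerate}
\end{pro}

For the first part, note that $\chi_n\ge n\inf\Lambda$ while $D_n\le n+1$. The
second part is proved in the Appendix.

\section{Applications to wreath products}

\subsection{Return probabilities}

Let $\nu$ be a symmetric probability measure on a countable group $K$, and assume
that $\nu$ is not a point mass. Let $\rho$ be the norm of convolution by $\nu$ on
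$\ell^2(K)$, and let $\sigma$ be its spectral measure at $\delta_{e_K}$. Set
$F_K(0)=0$ and
\[
F_K(s)=-\log\int|t/\rho|^{2s}\,d\sigma(t),\qquad s>0,
\]
so that $\nu^{(2m)}(e_K)=\rho^{2m}e^{-F_K(m)}$.

The function $F_K$ is admissible. It is concave by H\"older's inequality, and it
is $o(s)$ because $\rho$ is the maximum of $|t|$ on the support of $\sigma$. If it
vanished identically, we would have $\nu^{(2)}=\rho^2\delta_{e_K}$, and $\nu$ would
be a point mass.

\begin{theo}\label{th-wreath}
If $G$ is amenable, the measure $q=\nu*\mu*\nu$ on $K\wr G$ satisfies
\[
\log\big(\rho^{-4n}q^{(2n)}(e)\big)\sim-\chi_{F_K}(2n).
\]
If $K$ is finite, $\nu$ is uniform and \eqref{R} holds, then, with $\beta=\log|K|$,
\[
\log q^{(2n)}(e)=-\chi_{2n}+O\big(\chi_{2n}^{3/2}n^{-1/2}\big).
\]
\end{theo}

\begin{proof}
On the event $\{X_n=e\}$, the lamp at $x$ is switched $2l(n-1,x)$ times. As in
\cite{PS}, this gives
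\[
q^{(n)}(e)=\rho^{2n}\,\E\Big(e^{-\sum_xF_K(l(n-1,x))}\one_{\{X_n=e\}}\Big).
\]
Replacing $l(n-1,\cdot)$ by $l(n,\cdot)$ changes the exponent by at most $F_K(1)$.
Apply Theorems \ref{th-main} and \ref{th-error}. In the uniform case, $\rho=1$ and
$F_K=\log|K|\cdot\one_{(0,\infty)}$.
\end{proof}

\subsection{Examples}

In this subsection the lamp groups are finite and non-trivial, and the switch
measures are uniform. If $\Lambda(v)\sim\Lambda_0v^{-1/\tau}$, minimizing in
\eqref{chin} gives
\begin{equation}\label{power}
\chi_n\sim(1+\tau)\beta^{\frac1{1+\tau}}(\Lambda_0n/\tau)^{\frac\tau{1+\tau}}.
\end{equation}

\begin{exa}[A nilpotent base]
Let $G$ be the discrete Heisenberg group, and let $\mu$ be finitely supported with
$\mu(e)\ge1/2$. By Alexopoulos \cite{Al}, the local limit theorem \eqref{llt} below
holds with $\tau=2$, where $p_t$ is the heat kernel of a sub-Laplacian on the real
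Heisenberg group. Let $\Lambda_0$ be the Faber--Krahn constant of this
sub-Laplacian. Proposition \ref{pro-nil} and \eqref{power} give
\[
\log q^{(2n)}(e)\sim-3(\log|K|)^{1/3}(\Lambda_0n)^{2/3}.
\]
\end{exa}

\begin{exa}[A base of exponential growth]
Assume that $\Lambda(v)\sim\Lambda_0v^{-1/\tau}$ on $G$, and let $\Lambda_q$ be the
spectral profile of $q$ on $K\wr G$. We claim that
\[
\Lambda_q(V)\sim\Lambda_0m^{-1/\tau},\qquad m=\log V/\log|K|.
\]
For the upper bound, lift a function on $A\subset G$ to the $|A||K|^{|A|}$ elements
whose position and lit lamps lie in $A$. The lift has the same Rayleigh quotient.
For the lower bound, taking traces gives $(1-\Lambda_q(V))^k\le Vq^{(k)}(e)$ for
even $k$. Use Theorem \ref{th-lamp} and \eqref{power} with $\beta=\log|K|$ and
$k\sim\tau\beta m^{1+1/\tau}/\Lambda_0$.

Theorem \ref{th-lamp} can now be applied again, with base $(K\wr G,q)$. Starting
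from simple random walk on $\Z$, where $\Lambda(v)\sim\pi^2/(2v^2)$, we get a walk
$q'$ on $\Z_2\wr(\Z_2\wr\Z)$ with
\[
\log q'^{(2n)}(e)\sim-\pi^2(\log2)^2\,\frac n{(\log n)^2}.
\]
The order $n/(\log n)^2$ is due to Erschler \cite{Er}.
\end{exa}

\section{Proofs of the large deviation estimates}\label{sec-proofs}

In this section $G$ is amenable and $F$ is admissible. Since $Z^e_n\le Z_n$ and
$Z_{n+1}\le Z_n$, and since $\chi_F(n)\le\chi_F(n+1)\le(1+1/n)\chi_F(n)$, it is
enough to bound $Z_n^e$ from below for even $n$ and to bound $Z_n$ from above.

\subsection{The lower bound}

\begin{pro}
For even $n$, we have $\log Z^e_n(F)\ge-(1+o(1))\chi_F(n)$.
\end{pro}

\begin{proof}
Fix $\epsilon>0$ and choose $b$ with $F(b^2)\le\epsilon b^2$. Write
$\chi=\chi_F(n)$, and take $f$ with $\|f\|^2=n$ and $J(f)\le\chi+1$. Put
$A=\{f>b\}$ and $g=(f-b)_+$. Then $|A|=O(\chi)$, and $\|g\|^2\sim n$ by
\eqref{trunc}.

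For $x\in A$, let $V(x)$ be the right derivative of $F$ at $f(x)^2$. By concavity,
$0\le V\le\epsilon$ and $Vf^2\le F(f^2)$. For a path that stays in $A$, concavity
also gives
\[
\sum_xF(l(n,x))\le\sum_A\big(F(f^2)-Vf^2\big)+\sum_{k=0}^nV(X_k).
\]
Let $Q=e^{-V/2}P_Ae^{-V/2}$, and let $r$ be its largest eigenvalue. As $n$ is even,
some $x\in A$ has $Q^n(x,x)\ge r^n/|A|$. By translation invariance we may start the
walk at this $x$. Hence
\[
-\log Z_n^e(F)\le\sum_A\big(F(f^2)-Vf^2\big)-n\log r+\log|A|+\epsilon.
\]
The test vector $e^{V/2}g$ gives
\[
r\ge\frac{\|g\|^2-\En(f)}{\|g\|^2+e^\epsilon\sum_AVf^2}.
\]
Both $\En(f)$ and $\sum_AVf^2$ are $o(n)$. Therefore
$-n\log r\le(1+o(1))(\En(f)+e^\epsilon\sum_AVf^2)$, and
$-\log Z^e_n(F)\le(e^\epsilon+o(1))\chi$.
\end{proof}

\subsection{The upper bound}

Let $(Y_t)$ be the continuous time walk with generator $P-I$. Let $L_t(x)$ be the
time it spends at $x$ during $[0,t]$. For $c>0$, set $g_t=\sqrt{c+L_t}-\sqrt c$.

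\begin{lem}\label{lem-mart}
For every net $S$ and all $c,t>0$,
\[
\E\exp\Big(\En(H_Sg_t)-\frac12\sum_{x\in S}\log\big(1+L_t(x)/c\big)\Big)\le1.
\]
\end{lem}

\begin{proof}
Put $f_t=H_Sg_t$ and $u_t=\sqrt c+f_t\ge\sqrt c$. By Dynkin's formula for the
Markov process $(Y_t,L_t)$,
\[
M_t=\frac{u_t(Y_t)}{\sqrt c}\exp\Big(\int_0^t
\frac{(I-P)u_s-\partial_su_s}{u_s}(Y_s)\,ds\Big)
\]
is a positive local martingale with $M_0=1$. Hence $\E M_t\le1$.

On $S$ we have $u_s=\sqrt{c+L_s}$, and $u_s$ does not change while $Y_s\notin S$.
Thus
\[
\int_0^t\frac{\partial_su_s}{u_s}(Y_s)\,ds
=\frac12\sum_{x\in S}\log\big(1+L_t(x)/c\big).
\]
Next, $(I-P)f_s=(I-P)u_s$ is supported in $S$, and for $x\in S$ we have
$\partial_sf_s(x)=\one_{\{Y_s=x\}}/(2u_s(x))$. Therefore
\[
\frac d{ds}\En(f_s)=2\langle(I-P)f_s,\partial_sf_s\rangle
=\frac{(I-P)u_s}{u_s}(Y_s).
\]
So $M_t$ is at least the exponential in the statement.
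\end{proof}

\begin{pro}\label{pro-cont}
As $t\to\infty$, $\log\E(e^{-\sum_xF(L_t(x))})\le-(1-o(1))\chi_F(t)$.
\end{pro}

\begin{proof}
Fix a small $\eta>0$ and an integer $m\ge\eta^{-2}$. Let $S_0=G$, and let
$S_1,\dots,S_m$ be disjoint nets. Write $\chi=\chi_F(t)$ and choose
$c=\eta t/\chi$. By Lemma \ref{lem-basic}, $c\to\infty$. Drop the index $t$ from
$g_t$ and $L_t$, and set
\[
W=\frac1{m+1}\sum_{j=0}^m\En(H_{S_j}g),\qquad\Phi=\sum_xF(L(x)).
\]
Each site lies in at most two of the nets, and $\sum_x\log(1+L(x)/c)\le t/c$. Lemma
\ref{lem-mart} and H\"older's inequality give
\begin{equation}\label{W}
\E(e^W)\le e^{t/((m+1)c)}\le e^{\eta\chi}.
\end{equation}
We claim that, uniformly over all paths,
\begin{equation}\label{claim}
(1+\eta)(W+\Phi)\ge\big(1-4\sqrt{\eta/F(1)}-o(1)\big)\chi.
\end{equation}
Since $e^{-\Phi}=e^We^{-(W+\Phi)}$ and $\eta$ is arbitrary, \eqref{W} and
\eqref{claim} prove the proposition.

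To prove \eqref{claim}, we may assume that $W+\Phi\le\chi$. The term $j=0$ then
gives $\En(g)\le(m+1)\chi$. Choose $j$ such that $f=H_{S_j}g$ has $\En(f)\le W$, and
put $w=f-g$. By \eqref{harm}, $\|w\|^2\le C_\eta\chi$. We use $h=(f-\sqrt c)_+$ as a
test function. It satisfies $\En(h)\le W$.

Where $w\le\sqrt c$, we have $h^2\le g^2\le L$. Where $w>\sqrt c$, we have
$h^2\le(1+\eta)L+(1+\eta^{-1})w^2$ and $F(w^2)\le w^2F(c)/c$. By subadditivity and
concavity,
\[
\sum_xF(h(x)^2)\le(1+\eta)\Phi+(1+\eta^{-1})\frac{F(c)}c\|w\|^2
\le(1+\eta)\Phi+o(\chi).
\]
On the other hand, $h\ge(\sqrt L-2\sqrt c)_+-|w|$. Applying \eqref{trunc} to
$\sqrt L$ gives
\[
\|h\|\ge\sqrt t-\sqrt{4c\chi/F(4c)}-\sqrt{C_\eta\chi}
\ge\sqrt t\,\big(1-2\sqrt{\eta/F(1)}-o(1)\big).
\]
Now \eqref{scale}, applied to $h$, gives \eqref{claim}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-main}]
Construct $Y$ from $X$ with independent exponential holding times of mean one. Let
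$T$ be the sum of the first $n+1$ of them. Then $\E(L_T(x)\mid X)=l(n,x)$. Jensen's
inequality, for the exponential and then for $F$, gives
\[
\E\Big(e^{-\sum_xF(L_T(x))}\Bigm|X\Big)\ge e^{-\sum_xF(l(n,x))}.
\]
With $t=(1-\eta)n$ we obtain
$Z_n(F)\le\E(e^{-\sum_xF(L_t(x))})+\mathbf P(T<t)$. The last term is exponentially
small in $n$, whereas $\chi_F(n)=o(n)$. By \eqref{scale},
$\chi_F(t)\ge(1-\eta)\chi_F(n)$. Apply Proposition \ref{pro-cont} and let
$\eta\to0$.
\end{proof}

\subsection{The error term}

We now prove Theorem \ref{th-error}. Let $F=\beta\one_{(0,\infty)}$, let $n$ be
large, and set
\[
\lambda_n=\chi_n/n=o(1),\qquad\Sigma=\lambda_n\sqrt{n\chi_n/\beta}.
\]
We must show that $\log Z_n=-\chi_n+O(\Sigma)$.

Let $v$ attain the minimum in \eqref{chin}, so that $v\le\chi_n/\beta$ and
$\Lambda(v)\le\lambda_n$. A unit vector supported on $v$ points has an entry whose
square is at least $1/v$. So \eqref{res} gives $R(\lambda_n)\ge1/(2v\lambda_n)$, and
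\eqref{R} gives $\lambda_n^{1-a}\ge c/\chi_n$. As $a<1/2$, the quantity $\Sigma$
grows at least like a positive power of $\chi_n$. In particular,
$\log\chi_n=O(\Sigma)$.

For even $n$, taking the trace of $P_A^n$ with $|A|\le v$ gives
\[
Z_n^e\ge v^{-1}e^{-\beta v}(1-\Lambda(v))^n
\ge\exp(-\chi_n-n\lambda_n^2-\log v)=e^{-\chi_n-O(\Sigma)}.
\]
It remains to prove the upper bound. Let $\delta\in(0,1/2)$ be a constant to be
chosen later.

\medskip\noindent\emph{Step 1: a function attached to the range.}
For a finite set $A$ and $0\le\lambda<\lambda(A)$, put
$u^\lambda_A(x)=\E_x((1-\lambda)^{-\tau_A})$, where $\tau_A$ is the first time at
which the walk is outside $A$. This function increases with $A$ and with $\lambda$.
It satisfies
\begin{equation}\label{u}
u_A^\lambda=1\text{ off }A,\qquad Pu_A^\lambda=(1-\lambda)u_A^\lambda\text{ on }A.
\end{equation}
On $A$ we have $u^\lambda_A-1=\lambda(1-\lambda-P_A)^{-1}\one$. The norm of this
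vector increases continuously from $0$ to $\infty$ on $[0,\lambda(A))$.

Suppose that $\beta|A|\le\chi_n$. Let $\lambda_A$ be the largest $\lambda\le\lambda_n$
in $[0,\lambda(A))$ with $\|u^\lambda_A-1\|^2\le\delta^2n$, and set
$f=(u_A^{\lambda_A}-1)/\delta$. Then either $\|f\|^2=n$ or $\lambda_A=\lambda_n$. By
\eqref{u} and the Cauchy--Schwarz inequality,
\begin{equation}\label{feq}
(I-P)f=\lambda_A(f+1/\delta)\text{ on }A,\qquad\lambda_n\|f\|_1\le\Sigma.
\end{equation}
Define
\[
N(t)=\#\{x\in A:f(x)\le t\},\qquad U=n\lambda_A+\beta|A|-\chi_n+\Sigma/\delta.
\]
We claim that, for all $t\ge0$,
\begin{equation}\label{levels}
\En(f\wedge t)\le(t+1/\delta)\Sigma,\qquad\beta N(t)\le U+2t\Sigma.
\end{equation}
The first bound follows from $\En(f\wedge t)\le\En(f,f\wedge t)$ and \eqref{feq}. The
second is clear if $\lambda_A=\lambda_n$. Otherwise $\|f\|^2=n$, so that
$\En(f)\le n\lambda_A+\Sigma/\delta$ and $\|(f-t)_+\|^2\ge n-2t\|f\|_1$. Then
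\eqref{scale}, applied to $(f-t)_+$, gives
\[
\chi_n-2t\Sigma\le n\lambda_A+\Sigma/\delta+\beta(|A|-N(t)),
\]
which is the claim. Note that \eqref{levels} implies $U\ge0$.

\medskip\noindent\emph{Step 2: dyadic levels.}
For $j\ge1$, set $s_j=\delta4^{-j}$ and $\|h\|_{(j)}^2=\En(h)+s_j\|h\|^2$. Let
$\theta:[0,\infty)\to[0,1]$ be $4$-Lipschitz, equal to $1$ on $[1/2,1]$, and equal to
$0$ outside $(1/4,2)$. Put $\psi_j=\theta(2^{-j}f)$. This function is supported in
$A$ and is a $2^{2-j}$-Lipschitz function of $f\wedge2^{j+1}$. By \eqref{levels},
\begin{equation}\label{psi}
\|\psi_j\|_{(j)}^2\le C_\delta2^{-j}\Sigma+s_jU/\beta.
\end{equation}
Let $\phi_{j,x}=(1+s_j-P)^{-1}\delta_x/(2R(s_j))$. Expanding the square shows that
\begin{equation}\label{perc}
h(x)\ge\frac12\quad\Longrightarrow\quad
\|h-\phi_{j,x}\|_{(j)}^2\le\|h\|_{(j)}^2-\frac1{4R(s_j)}.
\end{equation}

\medskip\noindent\emph{Step 3: a supermartingale.}
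Fix $\lambda\in[0,\lambda_n]$. We run a random procedure alongside the walk, using
independent randomness. It does not depend on $A$ or $f$. It maintains a finite set
$B$ and functions $h_1,h_2,\dots$, starting from $B=\emptyset$ and $h_j=0$. A time
$k\ge0$ at which $X_k\notin B$ is called an \emph{exit}. At each exit we perform (a)
and then (b).
\begin{itemize}
\item[(a)] Add $X_k$ to $B$. Draw an integer $j\ge0$, giving probability $1-\delta$
to $0$ and probability $\delta2^{-j}$ to each $j\ge1$. If $j\ge1$, replace $h_j$ by
$h_j+\phi_{j,X_k}$.
\item[(b)] While there is a pair $(x,j)$ with $x\notin B$ and $h_j(x)>1/2$, take the
first such pair in a fixed enumeration. With probability $1-s_j$, add $x$ to $B$.
With probability $s_j$, replace $h_j$ by $h_j-\phi_{j,x}$.
\end{itemize}
The procedure \emph{fails} if (b) does not terminate, or if it terminates with
$\lambda(B)\le\lambda$. Let $B_k$ be the set $B$ at the end of time $k$. Put
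$M^\lambda_k=0$ from the time of failure on, and before that time put
\[
M^\lambda_k=(1-\lambda)^{-k}\,u^\lambda_{B_k}(X_k)
\prod_{\text{exits }i\le k}u^\lambda_{B_i}(X_i)^{-1}.
\]
Then $M^\lambda_0\le1$. Whether or not $k+1$ is an exit, we have before failure
\[
M^\lambda_{k+1}\le M^\lambda_k\,
\frac{u^\lambda_{B_k}(X_{k+1})}{(1-\lambda)u^\lambda_{B_k}(X_k)}.
\]
Since $X_k\in B_k$, \eqref{u} shows that $M^\lambda$ is a supermartingale. Thus
$\E M_n^\lambda\le1$.

\medskip\noindent\emph{Step 4: one run of the procedure.}
Fix a path $X_0,\dots,X_n$ whose range $A$ satisfies $\beta|A|\le\chi_n$. Take $f$
and $\psi_j$ as above, and let $\lambda=\lfloor n\lambda_A\rfloor/n$. Consider the
run of the procedure in which the draws come out as follows:
\begin{itemize}
\item in (a), $j$ is the least integer $j\ge0$ with $f(X_k)\le2^j$;
\item in (b), $x$ is added to $B$ exactly when $\psi_j(x)>0$.
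\end{itemize}
In this run $B\subset A$ at all times. So $\lambda(B)>\lambda$ and
$1\le u_B^\lambda\le1+\delta f$.

When $h_j$ is changed in (a), we have $\psi_j(X_k)=1$. We also have
$h_j(X_k)\le1/2$, because $X_k$ was outside $B$ when (b) last terminated (or because
$k=0$). When $h_j$ is changed in (b), we have $\psi_j(x)=0$ and $h_j(x)>1/2$. In both
cases \eqref{perc} shows that $\|\psi_j-h_j\|_{(j)}^2$ drops by at least
$1/(4R(s_j))$. Hence $h_j$ is changed at most $4R(s_j)\|\psi_j\|_{(j)}^2$ times. This
number is zero for large $j$, and $A$ is finite, so the run does not fail.

Let $\pi$ be the probability of this run, given the path. Then
\[
\E(M^\lambda_n\mid X)\ge e^{\lambda n-\Delta},\qquad
\Delta=-\log\pi+\sum_{\text{exits }k\le n}\log(1+\delta f(X_k)).
\]
There are three kinds of contribution to $\Delta$.
\begin{itemize}
\item A change of $h_j$ contributes at most $\log(1/s_j)$. In (a) this holds because
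$1+\delta2^j\le2^j$.
\item An exit with $j=0$ contributes at most $3\delta$. There are at most $N(1)$ of
these.
\item Adding $x$ to $B$ in (b), with index $j$, contributes at most $2s_j$. There are
at most $N(2^{j+1})$ of these for each $j$.
\end{itemize}
By \eqref{levels} and \eqref{psi}, it follows that
\[
\Delta\le\frac{\kappa(\delta)}\beta\,U
+C_\delta\Sigma\Big(1+\sum_{j\ge1}2^{-j}R(s_j)\log\frac1{s_j}\Big),
\]
where
\[
\kappa(\delta)=3\delta+\sum_{j\ge1}s_j\Big(2+4R(s_j)\log\frac1{s_j}\Big).
\]
By \eqref{R}, both series converge and $\kappa(\delta)\to0$ as $\delta\to0$. Choose
$\delta$ with $\kappa(\delta)\le\beta$. Then $\Delta\le U+C\Sigma$, and the
definition of $U$ gives
\[
e^{-\beta D_n}\le e^{-\chi_n+1+C'\Sigma}\,\E(M^\lambda_n\mid X).
\]
As the path varies, $\lambda$ takes at most $\chi_n+1$ values. The paths with
$\beta D_n>\chi_n$ contribute at most $e^{-\chi_n}$ to $Z_n$. Therefore
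$Z_n\le(\chi_n+2)e^{-\chi_n+1+C'\Sigma}$, which proves Theorem \ref{th-error}.\qed

\section{Appendix}

\subsection{Simple random walk}

We prove Theorem \ref{th-srw}. Put $r=n^{1/(d+2)}$. Since
$\Lambda(v)\asymp v^{-2/d}$, we have $\chi_n\asymp r^d$ and $\Sigma\asymp r^{d-1}$.
In view of Theorem \ref{th-error}, it suffices to show that
\begin{equation}\label{two}
\log Z_n\ge-\chi_n+cr^{d-1}\quad\text{and}\quad
\chi_n=c_{d,\beta}r^d+O(r^{d-1}).
\end{equation}

Let $A$ minimize $n\lambda(A)+\beta|A|$. Then $|A|\asymp r^d$. Let $f\ge0$ be its
principal eigenfunction with $\|f\|^2=n$, so that $J(f)=\chi_n$. For $y\notin A$,
raising $f(y)$ to $Pf(y)$ lowers $\En(f)$ by $Pf(y)^2$ and adds at most one point to
the support. By \eqref{scale}, $Pf(y)^2\le\beta$. Hence $Pf\le f+\sqrt\beta$
everywhere, and $f(x)\le2d(f(y)+\sqrt\beta)$ for neighbors $x,y$. So there is a
constant $b$ such that $f\le b$ within graph distance $d$ of the complement of $A$.

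Let $\omega$ be a random set that contains each site independently with probability
$e^{-\beta}$. For any starting point, $Z_n$ is the probability that the walk stays in
$\omega$ up to time $n$. Averaging over starting points in $A$ gives
\[
Z_n\ge|A|^{-1}\,\E\big((1-\lambda(A\cap\omega))^n\big).
\]
By the isoperimetric inequality, we can choose a set $A_0$ of inner boundary points
of $A$ with $|A_0|\asymp r^{d-1}$. For $T\subset A_0$, the test function
$f\one_{A\setminus T}$ gives
\[
1-\lambda(A\setminus T)\ge(1-\lambda(A))(1-2b^2|T|/n).
\]
Summing over the events $\{A\cap\omega=A\setminus T\}$, we get for large $n$
\[
Z_n\ge|A|^{-1}e^{-\beta|A|}(1-\lambda(A))^n
\big(1+(e^\beta-1)e^{-4b^2}\big)^{|A_0|}.
\]
Since $n\lambda(A)^2=O(r^{d-2})$, this proves the first part of \eqref{two}.

For $\phi\in H^1(\mathbb R^d)$, let
$J_c(\phi)=\frac1{2d}\int|\nabla\phi|^2+\beta|\{\phi\ne0\}|$. By the Faber--Krahn
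inequality, the minimum of $J_c$ subject to $\int\phi^2=t$ is
$c_{d,\beta}t^{d/(d+2)}$. It is attained by the eigenfunction of a ball.

Let $\tilde f$ be the multilinear interpolation of $f$, and let
$\phi=(\tilde f-b)_+$. By convexity, $\frac1{2d}\int|\nabla\phi|^2\le\En(f)$. The
function $\phi$ vanishes on each unit cube with a vertex outside $A$. Thus
$J_c(\phi)\le\chi_n$. Also
\[
\|\phi\|_2\ge\sqrt n-C\sqrt{\En(f)}-C\sqrt{|A|}\ge\sqrt n\,(1-C'/r).
\]
Hence $\chi_n\ge c_{d,\beta}r^d-O(r^{d-1})$.

Conversely, let $\phi$ be the minimizer for $t=n$, and put $f_z(x)=\phi(x+z)$ for
$z\in[0,1]^d$. The average of $J(f_z)$ over $z$ is at most $J_c(\phi)$. The function
$\phi^2$ is $O(r)$-Lipschitz and is supported in a ball of radius $O(r)$. So
$\|f_z\|^2\ge n(1-C/r)$ for all $z$. By \eqref{scale},
$\chi_n\le c_{d,\beta}r^d+O(r^{d-1})$.\qed

\subsection{Spectral profiles of nilpotent lattices}

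Let $G$ be a lattice of covolume one in a simply connected nilpotent Lie group
$\mathbf G$. Let $(\delta_t)_{t>0}$ be a one-parameter group of automorphisms that
multiply volume by $t^\tau$ and contract $\mathbf G$ to $e$ as $t\to0$. Let
$p_t=t^{-\tau}p_1\circ\delta_t^{-1}$ be the continuous densities of a symmetric
convolution semigroup. By scaling, its spectral profile has the form
$\Lambda_0v^{-1/\tau}$. The constant $\Lambda_0$ is positive because
$p_t\le t^{-\tau}p_1(e)$.

\begin{pro}\label{pro-nil}
Assume that $\mu(e)\ge1/2$ and
\begin{equation}\label{llt}
\lim_{k\to\infty}\sup_{x\in G}\big|k^\tau\mu^{(k)}(x)-p_1(\delta_k^{-1}x)\big|=0.
\end{equation}
Then $\Lambda(v)\sim\Lambda_0v^{-1/\tau}$.
\end{pro}

\begin{proof}
We first make an observation valid on both $G$ and $\mathbf G$. Let $T_k$ be $P^k$ or
convolution by $p_k$, with $k$ even. For $f\ge0$ of norm one, put
$\epsilon_k(f)=1-\langle T_kf,f\rangle$. The spectral theorem gives
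$\epsilon_k(f)\le k\En(f)$.

Suppose that $\epsilon_k(f)\le\epsilon<1/16$ and that the support of $f$ has measure
at most $v$. By the spectral theorem, $g=T_{k/2}f$ satisfies $k\En(g)\le\epsilon$ and
$\|g-f\|^2\le\epsilon$. So $(g-\epsilon^{1/4}v^{-1/2})_+$ has norm at least
$1-2\epsilon^{1/4}$, and its support has measure at most $(1+\sqrt\epsilon)v$. Hence
the profile of the space in question satisfies
\begin{equation}\label{smooth}
k\Lambda\big((1+\sqrt\epsilon)v\big)\le\epsilon(1-2\epsilon^{1/4})^{-2}.
\end{equation}

Let $\Omega$ be a bounded fundamental domain. Extend functions on $G$ to be constant
on each cell $x\Omega$. On such functions, the quadratic form of $p_k$ is that of the
probability measure
$\bar p_k(y)=\int_\Omega\int_\Omega p_k(z^{-1}yz')\,dz\,dz'$ on $G$. When
$\delta_k^{-1}y$ lies in a fixed compact set, both $k^\tau\bar p_k(y)$ and
$k^\tau\mu^{(k)}(y)$ equal $p_1(\delta_k^{-1}y)+o(1)$. A large compact set carries
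almost all the mass of $p_1$, so $\|\bar p_k-\mu^{(k)}\|_1\to0$. The two versions of
$\epsilon_k(f)$ therefore differ by $o(1)$, uniformly in $f$.

Fix a small $\eta>0$ and let $k\sim\eta v^{1/\tau}$. Suppose that
$v^{1/\tau}\Lambda(v)\to\ell<\infty$ along a subsequence. Near-minimizers on $G$,
viewed on $\mathbf G$, eventually have $\epsilon_k\le\eta\ell+\eta^2$. Applying
\eqref{smooth} on $\mathbf G$ and letting $\eta\to0$ gives $\ell\ge\Lambda_0$.

Conversely, by approximation in $L^2$ there is a continuous $\phi\ge0$ of norm one,
with compact support of measure less than one, such that
$1-\langle T_\eta\phi,\phi\rangle\le\eta\Lambda_0+\eta^2$. Restrict
$\phi\circ\delta^{-1}_{v^{1/\tau}}$ to $G$ and normalize it. For large $v$, the result
is supported on at most $v$ points and has $\epsilon_k\le\eta\Lambda_0+2\eta^2$.
Applying \eqref{smooth} on $G$ and letting $\eta\to0$ gives
$\limsup v^{1/\tau}\Lambda(v)\le\Lambda_0$.
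\end{proof}

\subsection{A non-symmetric counterexample}

We prove the second part of Proposition \ref{pro-needed}. Let $\mu_0$ be a
probability measure on $\Z\cap[-M,M]$ with mean $m_0>0$, and let $\epsilon>0$. We
construct an integer $n>1/\epsilon$ and a finitely supported $\mu$ with positive mean
such that $\|\mu-\mu_0\|_1<\epsilon$ and
\begin{equation}\label{bad}
-\log Z_n^e<\epsilon\min\{\chi_n,n\}.
\end{equation}

This is enough. For fixed $n$, both sides of \eqref{bad} are continuous in
$\mu\in\ell^1$, because only sets with at most $n+1$ points matter in $\chi_n$. Start
from a measure charging $\pm1$, and iterate the construction with $\epsilon$
decreasing fast enough. The limit measure charges $\pm1$ and satisfies all the
inequalities \eqref{bad}. As $\mu^{(n)}(0)\ge Z_n^e$, it has the required properties.

Fix an integer $m\ge2$ and let $r$ be a large integer. Put $L=2^r$ and
$n=r(r^2+m+1)$. With $\mathcal U$ the uniform measure on $\{2L,\dots,4L\}$, let
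\[
\mu=(1-r^{-2})\mu_0+r^{-2}\Big(\frac m{m+1}\,\mathcal U+\frac1{m+1}\,\delta_{-3mL}\Big).
\]
The measure in the last bracket has mean zero, so $\mu$ has positive mean. We call
the three kinds of step short, forward and backward.

\medskip\noindent\emph{The expectation.}
Consider a trip from $0$ to $0$ made of $r^2$ short steps, one backward step and $m$
forward steps. The forward steps hit any prescribed sum within $Mr^2$ of $3mL$ with
conditional probability at least $c_m/L$. So such a trip has probability at least
$c'_mr^{-2m-2}/L$. It visits at most $m$ sites outside $[-Mr^2,Mr^2]$. Making $r$
trips gives, for large $r$,
\[
-\log Z_n^e\le2Mr^2+r^2\log2+O_m(r\log r)\le(2M+1)r^2.
\]

\medskip\noindent\emph{The variational problem.}
Let $|A|\le v=\sqrt m\,r^2$. For a closed path in $A$, let $s$ be the sum of its short
steps, and let $f$ and $b$ be the numbers of its forward and backward steps. A simple
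cycle has $|s|\le Mv<L$. So either $s=f=b=0$, or else $b\ge1$ and $4Lf\ge3mLb-L$,
which gives $f\ge mb/2$. In both cases
\[
s\le2Mvf/m\quad\text{and}\quad b\le f.
\]
Every closed path splits into simple cycles, so these inequalities hold for all closed
paths in $A$.

Set $\theta=m\log L/(8Mv)=\sqrt m\log2/(8Mr)$. Then
$e^{-\theta s}L^{f/2}L^{-b/4}\ge1$ on closed paths in $A$. Inserting this weight, and
summing over one step at a time, gives
\[
P_A^k(x,x)^{1/k}\le\sum_z\mu_0(z)e^{-\theta z}+vL^{-1/2}+L^{-1/4}
=1-(m_0+o(1))\theta.
\]
The spectral radius of $P_A$ is $\limsup_k(\mathrm{tr}\,P_A^k)^{1/k}$. Hence
$\Lambda(v)\ge(m_0+o(1))\theta$, and
\[
\chi_n\ge\min\{v,n\Lambda(v)\}\ge c\sqrt m\,r^2,
\]
where $c>0$ depends only on $\mu_0$. Choosing first $m$ and then $r$ large gives
\eqref{bad}.\qed

\end{document}
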